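\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}

\title{Regular primes and full level structures in the cyclotomic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for a regular prime $p\geq 17$, no elliptic curve over $\Q(\mu_{p^\infty})$ has all of its $p$-torsion defined over that field. The same holds for irregular primes whose index of irregularity is at most a fixed multiple of $\log p$. No condition is placed on the reduction of the curve, which may in particular be supersingular at $p$. The proof is a descent by modular units.
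\end{abstract}

\maketitle

\section{Introduction}

By the Weil pairing, a field over which an elliptic curve has full $p$-torsion contains $\mu_p$. Merel \cite{merel} and Merel--Stein \cite{merelstein} asked for which primes the field $\Q(\mu_p)$ itself suffices. We study this question over the whole cyclotomic tower $\Q(\mu_{p^\infty})$, where the degree of the field of definition is no longer bounded.

We prove the following:

\begin{theorem}\label{main}
There is an effectively computable absolute constant $C>1$ with the following property. Let $p\geq17$ be a prime with index of irregularity $\iota$, and assume that $p>C^{\iota}$. Then no elliptic curve $E$ over $\Q(\mu_{p^\infty})$ satisfies
\[
E[p]\subset E(\Q(\mu_{p^\infty})).
\]
In particular, for every regular prime $p\geq 17$, the only points of $X(p)$ over $\Q(\mu_{p^\infty})$ are the cusps.
\end{theorem}

Here $\iota$ is the number of even $k\in[2,p-3]$ for which $p$ divides the Bernoulli number $B_k$. For $p\leq5$ the curve $X(p)$ has genus $0$ and the conclusion is false.

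\begin{remark}
Theorem \ref{main} does not settle the question for all primes. The usual Poisson model predicts $\iota=O(\log p/\log\log p)$, and hence that the hypothesis holds for all large $p$. However, it is not known to hold for infinitely many $p$.

The hypothesis is used only to find two eigenspaces of the $p$-class group of $\Q(\mu_p)$ that vanish simultaneously. Which pairs of eigenspaces can be used depends on the reduction of $E$.
\end{remark}

\subsection{Descending the tower}

Set $K_n:=\Q(\mu_{p^n})$. Apart from a short argument over $K_1$, Theorem \ref{main} comes down to the following statement.

\begin{theorem}\label{descent}
Let $p$ be as in Theorem \ref{main}. Then $X(p)(K_n)=X(p)(K_{n-1})$ for all $n\geq2$.
\end{theorem}

Let $x\in X(p)(K_n)$ and let $\sigma$ generate $\Gal(K_n/K_{n-1})$. Certain products of modular units define \'etale $\mu_p$-covers of $X(p)$. Their values on $[\sigma x]-[x]$ are Kummer classes unramified outside $p$, and regularity forces the odd parts of these classes to be essentially trivial.

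By itself this says nothing when $\sigma x$ is $p$-adically very close to $x$. We show that the same restriction holds for every local point of the Jacobian whose logarithm lies in the $\Q_p$-span of the logarithms of global points. We may therefore rescale $[\sigma x]-[x]$ until the covers detect it. A computation of the leading terms of the units then gives a contradiction.

\subsubsection{Comparison with earlier work}

Merel and Stein \cite{merelstein}, building on \cite{merel} and on work of Halberstadt for $p=7$, showed that full $p$-torsion over $\Q(\mu_p)$ forces $p\in\{2,3,5,13\}$ or $p>1000$. Rebolledo \cite{rebolledo} excluded $p=13$. For curves defined over $\Q$, all abelian division fields were determined by Gonz\'alez-Jim\'enez and Lozano-Robledo \cite{gjlr}. Over the tower, the theorems of Kato \cite{kato} and Rohrlich \cite{rohrlich}, together with Faltings' theorem, show that $X(p)(\Q(\mu_{p^\infty}))$ is finite, but they do not determine this set.

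The combination of an Eisenstein descent with a first order computation on the curve is due to Mazur \cite{mazureis,mazuriso}. Descent by cuspidal covers under a regularity hypothesis was carried out for Fermat curves by Faddeev, and combined with $p$-adic integration by McCallum, see \cite{mccallum}. Our units are products of Siegel units \cite{kubertlang}, and we expand them by Kummer's method of logarithmic derivatives.

\subsection{Outline of the paper}

Section \ref{units} introduces the units and the part of the Tate module that they detect. In Section \ref{relations} we derive the relations that global points impose on their values. Section \ref{local} computes their leading terms, separately for each type of reduction. The two theorems are proved in Section \ref{proofs}.

\subsection{Notation}

Throughout, $p\geq17$. We fix a primitive $p$-th root of unity $\zeta$ and set $\pi:=\zeta-1$. The valuation $v$ on $\bar\Q_p$ is normalized by $v(\pi)=1$, so that $v(p)=p-1$. Thus $\exp$ and $\log$ are inverse isometries in valuations $>1$.

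Given $n$, we write $K:=K_n$ and let $L$ be its completion at the prime above $p$. The normalized valuation of $L$ is $\ord:=p^{n-1}v$. We set $L':=L(\pi^{1/12})$. This extension is totally ramified of degree $12$, and we write $\fm$ for the maximal ideal of $\CO_{L'}$. For $n\geq2$, the fields $F\subset L$ and $F'\subset L'$ are defined in the same way from $K_{n-1}$, and $\sigma$ is a generator of $\Gal(K/K_{n-1})=\Gal(L'/F')$.

We write $\omega$ for the mod $p$ cyclotomic character and for its Teichm\"uller lift. A superscript $(s)$ denotes the $\omega^s$-component for the action of the subgroup of order $p-1$ of $\Gal(K/\Q)$. If $\lambda\in L^\times$ and $\ord\lambda\equiv s\pmod{p-1}$, then $v(\lambda^{(s)})=v(\lambda)$.

\section{Basics on modular units}\label{units}

Let $X/\Q$ be the complete modular curve classifying triples $(E,P,C_0)$, where $P$ is a point of order $p$ and $C_0$ is a subgroup with $E[p]=\langle P\rangle\oplus C_0$. Over $K_1$ we identify $X$ with $X(p)$ by taking the generator $Q$ of $C_0$ that pairs with $P$ to $\zeta$. The Jacobian $J$ of $X$ has good reduction outside $p$. The cusp $\infty$ is given by the Tate curve with $q=t^p$, $P=t$ and $Q=\zeta$.

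Fix an integer $d>1$ that is a primitive root modulo $p$, and let $\psi_d$ be the $d$-th division polynomial.

\begin{definition}
A pair of integers $m=(r,l)$ is \textbf{admissible} if $r$ is even and $4\leq r\leq l\leq p-4$. We then set $i:=l-r$, $j:=p-1-l$, and
\[
U_m:=\prod_{(a,b)\in\F_p^2\setminus\{0\}}\psi_d(aP+bQ)^{a^ib^j}\in K_1(X)^\times/K_1(X)^{\times p}.
\]
\end{definition}

The exponents sum to zero in $\F_p$, so $U_m$ is independent of the Weierstrass model. On the Tate curve we have
\begin{equation}\label{tate}
\psi_d(u)=\pm u^{(d^2-d)/2}\frac{\Theta(u^d)}{\Theta(u)^{d^2}},\qquad
\Theta(u)=(1-u)\prod_{k\geq1}\frac{(1-q^ku)(1-q^k/u)}{(1-q^k)^2}.
\end{equation}

\begin{lemma}
The divisor of $U_m$ is divisible by $p$.
\end{lemma}

\begin{proof}
Away from the cusps, $\psi_d$ has neither zeros nor poles at points of order $p$. At a cusp, \eqref{tate} shows that the order of $\psi_d$ at a non-zero $p$-torsion point depends only on its class modulo the line $\mu_p$. The polynomial $a^ib^j$ vanishes at the origin and has degree $p-1-r<p-1$. Hence it sums to zero along every affine line in $\F_p^2$.
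\end{proof}

The class of $\frac1p\operatorname{div}U_m$ is thus a point of $J[p](K_1)$. Pairing with it gives a map $\varphi_m:J[p]\to\mu_p$. For every $K_1$-algebra $B$, the Kummer map followed by $\varphi_m$ is a homomorphism
\[
\kappa_m:J(B)\to H^1(B,\mu_p).
\]
We use this only when $B$ is factorial, in which case the target is $B^\times/B^{\times p}$. With the appropriate sign in the pairing, $\kappa_m([x']-[x])=U_m(x')/U_m(x)$. Multiplying $U_m$ by a constant does not change $\kappa_m$.

\begin{lemma}\label{summand}
The map $\varphi_m:J[p]\to\F_p(\omega^{1+j})$ is $G_\Q$-equivariant. It factors through a $G_\Q$-stable direct summand $\Lambda$ of $T_pJ$ such that every Jordan--H\"older factor of $\Lambda/p$ is $\omega^{1+j}$ or $\omega^{-i}$.
\end{lemma}

\begin{proof}
The diamond operator $\langle a\rangle$ replaces $(P,Q)$ by $(aP,a^{-1}Q)$. For $g\in G_\Q$, the basis attached to the point $gx$ is $(gP,\omega(g)^{-1}gQ)$. Reindexing the product gives, modulo $p$-th powers,
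\[
U_m(\langle a\rangle x)=U_m(x)^{a^{j-i}},\qquad U_m(gx)=g(U_m(x))^{\omega(g)^j}.
\]
This proves the equivariance, and also that $\varphi_m\circ\langle a\rangle=a^{j-i}\varphi_m$.

For primes $\ell\neq p$, the Eichler--Shimura relation on $T_pJ$ reads
\[
T_\ell=\Frob_\ell+\ell\langle\ell\rangle\Frob_\ell^{-1}.
\]
Hence $\varphi_m\circ T_\ell=(\ell^{1+j}+\ell^{-i})\varphi_m$. Let $\Lambda$ be the generalized eigenspace of $T_pJ$ for these eigenvalues modulo $p$ of the $T_\ell$ and $\langle a\rangle$. By the same relation and Chebotarev's theorem, $(g-\omega^{1+j}(g))(g-\omega^{-i}(g))$ is nilpotent on $\Lambda/p$ for all $g$. So $G_{K_1}$ acts unipotently, and the Jordan--H\"older factors are powers of $\omega$. Taking $g$ with $\omega(g)=d$ identifies them.
\end{proof}

\section{Relations among values of the units}\label{relations}

\subsection{Regular classes}

We call an odd class $s$ modulo $p-1$ \textbf{regular} if $(\Cl(K_1)\otimes\Z_p)^{(s)}=0$. By Herbrand's theorem, at most $\iota$ odd classes are not regular.

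If $s$ is regular, the $\omega^{1-s}$-component also vanishes, by the reflection theorem. Both components then vanish for every $K_n$, since only one prime ramifies in the tower and it is totally ramified. For these facts see \cite[\S\S6.3, 10.2, 13.3]{washington}.

Set $\CO:=\CO_K[1/p]$ and $\CS:=H^1(\CO,\mu_p)\subset K^\times/K^{\times p}$. The prime above $p$ is unique and principal. Therefore
\[
0\to\CO^\times/\CO^{\times p}\to\CS\to\Cl(K)[p]\to0,\qquad H^2(\CO,\mu_p)\cong\Cl(K)/p.
\]
The odd part of $\CO^\times\otimes\Z_p$ is $\mu_{p^n}$, so
\begin{equation}\label{oddpart}
\CS^{(s)}\subset\mu_{p^n}K^{\times p}/K^{\times p}\quad\text{for regular }s.
\end{equation}
By good reduction, $\kappa_m(J(K))\subset\CS$.

\subsection{The span of the global points}

\begin{prop}\label{span}
Let $m=(r,l)$ be admissible, and assume that $s$ and $r-s$ are regular. Let $y\in J(L)$ be such that $\log y$ lies in the $\Q_p$-span of $\log J(K)$. Then $\kappa_m(y)^{(s)}$ is represented by an element of $\mu_{p^n}$.
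\end{prop}

\begin{proof}
Set $\Lambda^*:=\operatorname{Hom}(\Lambda,\Z_p(1))$ and $k:=s+j$. By Lemma \ref{summand}, the Jordan--H\"older factors of $\Lambda^*/p$ are $\omega^a$ with $a\in\{-j,1+i\}$. We have
\[
H^2(\CO,\F_p(\omega^a))^{(-k)}\cong(\Cl(K)/p)^{(1-a-k)},
\]
and $1-a-k$ is congruent to $1-s$ or $r-s$. Both groups vanish. By d\'evissage and Nakayama's lemma, $H^2(\CO,\Lambda^*)^{(-k)}=0$. Hence
\[
H^1(\CO,\Lambda^*)^{(-k)}\to H^1(\CO,\Lambda^*/p)^{(-k)}
\]
is surjective.

Let $b\in\CS^{(1-s)}=H^1(\CO,\F_p(\omega^{-j}))^{(-k)}$. Its image under the dual of $\varphi_m$ lifts to a class in $H^1(\CO,\Lambda^*)$. The local Tate pairing with this class is a continuous homomorphism $f:J(L)\to\Z_p$, whose reduction modulo $p$ is the Hilbert symbol $(\kappa_m(\cdot),b)$.

By global reciprocity, $f$ vanishes on $J(K)$. Since $\Z_p$ is torsion free, $f$ is the composite of $\log$ with a $\Q_p$-linear form. Thus $f(y)=0$.

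The Hilbert symbol pairs the $\omega^s$-component only with the $\omega^{1-s}$-component. So $\kappa_m(y)^{(s)}$ is orthogonal to all of $\CS$. By Poitou--Tate duality \cite[\S8.6]{nsw}, the image of $\CS$ in $L^\times/L^{\times p}$ is its own orthogonal complement. We conclude by \eqref{oddpart}.
\end{proof}

\subsection{Rescaling}

For the rest of this section let $n\geq2$, and let $L'_0$ be the kernel of $\Tr_{L'/F'}$. On $L'_0$ the operator $\sigma-1$ is invertible, with inverse in $\Q[\sigma]$.

\begin{lemma}\label{localfield}\leavevmode
\begin{enumerate}
\item For non-zero $\lambda\in L'_0$ and $N\in\Z$, we have $v((\sigma-1)^N\lambda)>v(\lambda)+N-1$. If $\lambda\in L$, then $\lfloor v((\sigma-1)^N\lambda)\rfloor=\lfloor v(\lambda)\rfloor+N$.
\item For $b\in L'^\times$ we have $v(\sigma b/b-1)\geq1-p^{1-n}$, with equality if $v(b)\notin v(F'^\times)$.
\item If $\lambda\in L\cap L'_0$ satisfies $v(\lambda)>1$ and $\exp\lambda\in\mu_{p^n}L^{\times p}$, then $v(\lambda)\geq p-1$.
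\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta_n$ generate $\mu_{p^n}$. Then $\CO_L=\bigoplus_{a=0}^{p-1}\CO_F\zeta_n^a$, and on each summand with $a\neq0$ the operator $\sigma-1$ is multiplication by an element of valuation $1$. This gives (1) for $\lambda\in L$. The general case follows from $L'=\bigoplus_{c=0}^{11}L\pi^{c/12}$, whose summands have disjoint sets of valuations.

Part (2) is the standard description of the ramification break of $L'/F'$, computed at $b=\zeta_n-1$.

For (3), write $\lambda=p\log b$ with $b$ a principal unit of $L$. The norm of $b$ to $F$ has logarithm zero. It is thus a $p$-power root of unity, and hence the norm of one in $L$. By Hilbert's Theorem 90 we may assume $b=\sigma b'/b'$. Then $v(b^p-1)\geq p(1-p^{1-n})\geq p-1$ by (2).
\end{proof}

The next proposition is the form in which we use the global input.

\begin{prop}\label{key}
Let $x\in X(K)$, let $m=(r,l)$ be admissible, and let $w,\Upsilon\in L'^\times$ with $v(\Upsilon-1)>1$. Assume one of the following.
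\begin{enumerate}
\item $v(w)<2$, and $\Upsilon$ represents $\kappa_m([\sigma x]-[x])$ over $L'$ and has norm $1$ to $F'$.
\item $v(w)\geq2$, and there are a point $\mathbf x\in X(\CO_{F'}[[S]][1/p])$, a unit $u\in\CO_{F'}[[S]]^\times$ representing $U_m(\mathbf x)$ up to a constant, and $S_0\in\fm$, such that
\[
x=\mathbf x(S_0),\qquad v(\sigma S_0-S_0)=v(w),\qquad \Upsilon=u(\sigma S_0)/u(S_0).
\]
\end{enumerate}
If $s:=\ord(\Upsilon-1)$ is an odd integer such that $s$ and $r-s$ are regular, then
\[
v(\Upsilon-1)>v(w)+p-4.
\]
\end{prop}

\begin{proof}
In both cases $\log\Upsilon\in L'_0$. Set $\lambda:=(\Tr_{L'/L}\log\Upsilon)^{(s)}$. Since $\ord(\log\Upsilon)$ is the integer $s$, we have $v(\lambda)=v(\Upsilon-1)$.

In case (1), $\exp\lambda$ represents $\kappa_m(12[\sigma x]-12[x])^{(s)}$ over $L$. By \eqref{oddpart} and Lemma \ref{localfield}(3) we get $v(\lambda)\geq p-1$, which suffices.

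In case (2), let $T=(T_1,\dots,T_{\dim J})$ be coordinates on the formal group of the N\'eron model of $J$ over $\CO_{F'}$. The ring $\CO_{F'}[[T]][1/p]$ is factorial, so $\kappa_m$ of the universal formal point is represented by some $\Phi\in\CO_{F'}[[T]]$ with $\Phi(0)=1$. Since $\kappa_m$ is a homomorphism, $\dlog\Phi$ is translation invariant modulo $p$. It is therefore congruent modulo $p$ to an integral invariant differential $\nu$.

The N\'eron mapping property applies to $\CO_{F'}[[S]]$, which is a filtered colimit of smooth $\CO_{F'}$-algebras by Popescu's theorem. Hence $[\mathbf x(S)]-[\mathbf x(0)]$ is a point $T(S)$ of the formal group with integral coordinates. The series $\Phi(T(S))$ and $u$ agree up to a constant and a $p$-th power. So the pullback of $\nu$ is congruent to $\dlog u$ modulo $p$.

The integral from $S_0$ to $\sigma S_0$ of a differential with integral coefficients lies in $w\CO_{L'}$, because $v(w^k/k)\geq v(w)$ for all $k\geq1$. Therefore the vector $\mathbf v:=\log([\sigma x]-[x])$ has coordinates in $w\CO_{L'}\cap L'_0$, and
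\[
\nu(\mathbf v)\equiv\log\Upsilon\pmod{pw}.
\]

Set $N:=\lfloor v(w)\rfloor-2$ and $\mathbf v':=(\sigma-1)^{-N}\mathbf v$. By Lemma \ref{localfield}(1), the coordinates of $\mathbf v'$ have valuation $>1$. So $y':=\exp\mathbf v'$ is a point of $J(L')$. Modulo elements of valuation $>p$ we have
\[
\log\Phi(y')\equiv\nu(\mathbf v')\equiv(\sigma-1)^{-N}\log\Upsilon.
\]
The exponential of an element of valuation $>p$ is a $p$-th power. Thus, for $y:=\Tr_{L'/L}y'$, the class $\kappa_m(y)^{(s)}$ is represented by $\exp((\sigma-1)^{-N}\lambda)$.

Now $\log y=12\mathbf v'\in\Q[\sigma]\mathbf v$ lies in the span of $\log J(K)$. Proposition \ref{span} and Lemma \ref{localfield}(3) give $v((\sigma-1)^{-N}\lambda)\geq p-1$. Finally, by Lemma \ref{localfield}(1),
\[
v(\lambda)\geq p-1+N>v(w)+p-4.\qedhere
\]
\end{proof}

\section{Leading terms of the units}\label{local}

We use the Katz--Mazur model of $X(p)$ over $\Z_p[\zeta]$, see \cite[Chapters 5, 10 and 13]{katzmazur}. It is smooth away from the supersingular points. Its special fiber is a union of $p+1$ Igusa curves, permuted transitively by $\SL_2(\F_p)$. We write $\mathrm{Ig}$ for the component containing $\infty$.

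\subsection{Cusps and ordinary points}

For $\alpha,\beta\geq0$ with $\alpha+\beta$ odd, set
\[
f_{\alpha,\beta}:=\sum_{h,k\geq1}h^\alpha k^\beta t^{hk}\in\F_p[[t]],\qquad\theta:=t\frac{d}{dt}.
\]
Then $f_{\alpha,\beta}=f_{\beta,\alpha}$ and $\theta f_{\alpha,\beta}=f_{\alpha+1,\beta+1}$. These series are derivatives of Eisenstein series, up to constants. So they are functions on $\mathrm{Ig}$, regular away from the supersingular points. At an ordinary point, neither the derivation $\theta$ nor the discriminant $\Delta(t)$ vanishes, see \cite{katz}.

\begin{prop}\label{ordinary}
After multiplying $U_m$ by a constant, there is $\varepsilon\in\F_p^\times$ with the following property. In the local ring of the model at any non-supersingular point of $\mathrm{Ig}$, the class $U_m$ is represented by a unit
\[
u\equiv1+\varepsilon\pi^lf_{l-1,i}\pmod{\pi^{l+1}}.
\]
\end{prop}

\begin{proof}
We first work on the Tate curve. The monomial factors in \eqref{tate}, and those coming from the quasi-periodicity of $\Theta$, contribute $p$-th powers, since $\sum_bb^j=\sum_bb^{j+1}=0$. Reindexing the factors $\Theta(u^d)$, we find that, up to a constant and a $p$-th power,
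\[
U_m=\prod_{k\geq1}\prod_{b\in\F_p}(1-t^k\zeta^b)^{2(d^r-d^2)k^ib^j}.
\]
Here $d^r\neq d^2$ in $\F_p$.

Let $\pi_0\equiv\pi\pmod{\pi^2}$ be the truncated logarithm of $\zeta$. Modulo $\pi^{p-1}$, and with truncated logarithms,
\[
\log\frac{1-t^k\zeta^b}{1-t^k}\equiv-\sum_{c=1}^{p-2}\frac{(b\pi_0)^c}{c!}\sum_{h\geq1}h^{c-1}t^{hk}.
\]
The sum $\sum_bb^{j+c}$ is $0$ for $c<l$ and $-1$ for $c=l$. This gives the congruence for $t$-expansions.

The local ring at the given point is factorial, so $U_m$ is represented there by a unit $u$. The reduction of $u$ is a $p$-th power in $\F_p((t))$, and hence in the local ring of $\mathrm{Ig}$. We may thus assume $u\equiv1\pmod\pi$. Its expansion then differs from the one above by the $p$-th power of an element congruent to $1$ modulo $\pi$. Such a power is congruent to $1$ modulo $\pi^p$.
\end{proof}

We need enough of the $f_{\alpha,\beta}$ to be non-zero at a given point. For regular primes the first part of the next lemma suffices.

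\begin{lemma}\label{ordnonzero}
Let $\bar x$ be an ordinary point of $\mathrm{Ig}$.
\begin{enumerate}
\item The functions $f_{4,1},f_{6,1}$ do not both vanish at $\bar x$, and neither do $f_{5,2},f_{9,2}$.
\item Assume $p>48\iota+54$. Fix a parity, and two sets $\mathcal A,\mathcal B$, each of at most $\iota$ classes modulo $p-1$. Then $f_{\alpha,\beta}(\bar x)\neq0$ for some $\alpha\notin\mathcal A$ of that parity and some $\beta\notin\mathcal B$ of the other parity, with $\alpha\leq p-5$ and $2\leq\beta\leq\alpha-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to non-zero factors, the four functions in (1) are $\theta E_4$, $\theta E_6$, $\theta^2E_4$ and $\theta^2(E_4^2)$. So (1) follows from the identities
\[
3E_6\theta E_4-2E_4\theta E_6=1728\Delta,\qquad4E_4\theta^2E_4-5(\theta E_4)^2=960\Delta.
\]

For (2), write $\bar x=(\bar E,P)$. The point $P$ identifies the kernel of Frobenius with $\mu_p$. This singles out an invariant derivation $D$ and a Weierstrass function $\wp$ on $\bar E$. For $1\leq\alpha,\beta\leq p-2$, comparison of $t$-expansions on $\mathrm{Ig}$ gives
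\[
\sum_{a\in\F_p^\times}a^\alpha D^{\beta-1}\wp(aP)=
\begin{cases}2f_{\alpha,\beta}(\bar x)&\text{if }\alpha+\beta\text{ is odd,}\\0&\text{otherwise.}\end{cases}
\]
Let $H_\alpha$ be the function on $\bar E$ that vanishes at the origin and whose only poles are simple poles at the points $-aP$, $a\neq0$, with residues $a^\alpha$. By the addition formula, $DH_\alpha=-\sum_aa^\alpha\wp(\cdot+aP)$. The displayed sum is therefore $-D^\beta H_\alpha(0)$.

Suppose that (2) fails. Let $\alpha_0\in\{p-6,p-5\}$ have the given parity, and set $M:=4\iota+3$. For a polynomial $g(Z)=\sum_{k=0}^Mg_kZ^k$, put $H(g):=\sum_kg_kH_{\alpha_0-2M+2k}$. Consider the following linear conditions, at most $2\iota+1$ in number:
\begin{itemize}
\item $g_k=0$ whenever $\alpha_0-2M+2k\in\mathcal A$;
\item $D^\beta H(g)(0)=0$ for $\beta=1$, and for $\beta\in\mathcal B$ with $2\leq\beta\leq p-2$.
\end{itemize}
They force $H(g)$ to vanish at the origin to order at least $\alpha_0-2M-2$.

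There is a non-zero $g$ of degree $<M$ such that both $g$ and $Zg$ satisfy these conditions. The function $R:=H(Zg)/H(g)$ has degree at most
\[
p-1-(\alpha_0-2M-2)\leq2M+7.
\]
Comparing residues, $R(-aP)=a^2$ for all but at most $2M-1$ values of $a\in\F_p$. Hence
\[
R(\cdot+P)-2R+R(\cdot-P)-2
\]
has at least $p-3(2M-1)$ zeros and at most $3(2M+7)$ poles. As $p>12M+18$, it vanishes identically.

But $R$ is non-constant and has fewer than $p/2$ poles. So there is a point $Q_0$ such that $Q_0+P$ is a pole of $R$, while $Q_0$ and $Q_0-P$ are not. This is a contradiction.
\end{proof}

\subsection{Supersingular points}\label{sssection}

Let $\bar E:y^2=4x^3-g_2x-g_3$ be supersingular over $\F_p$. Let $e\in\{2,4,6\}$ be the order of its geometric automorphism group, and note that $e\mid p+1$.

The formal group of $\bar E$ has height $2$. So it has a parameter $z$ in which the group law is additive modulo terms of degree $p^2$ and $dx/y\equiv dz\pmod{z^{p^2-1}}$, see \cite{lazard}. We write
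\[
x=\wp(z)=z^{-2}\sum_{r\geq0}c_rz^r.
\]
For $r<p-1$ we have $c_r=0$ unless $e\mid r$.

Lift $z$ to the universal deformation over $\Z_p[[h]]$, where $h$ is the coefficient of $z^p$ in $[p](z)$. The ring $\mathcal R$ classifying Drinfeld bases $(P,Q)$ is regular, with parameters $z(P),z(Q)$. Over it, $[p](z)$ is a unit times $\prod_{a,b}(z-z(aP+bQ))$.

Comparing coefficients of $z^p$ shows that $h$ has order at least $p^2-p$ in $z(P),z(Q)$. Comparing coefficients of $z$, and using that $\mathcal R$ is normal, shows that $\pi$ is a unit times $z(Q)\prod_bz(P+bQ)$. Since $\mathcal R$ is regular of dimension $2$, this last relation presents it as a quotient of $\Z_p[\zeta][[z(P),z(Q)]]$.

On the region $|z(Q)|<|z(P)|$ we use the coordinates $\xi:=z(P)$ and $\eta:=z(Q)/z(P)$, and we set $A:=\Z_p[\zeta][[\xi,\eta]]$. The two relations become
\begin{equation}\label{annulus}
\pi=\xi^{p+1}\eta A_0\ \text{ with }A_0\in A^\times,\qquad h\in\xi^{p^2-p}A.
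\end{equation}

\begin{prop}\label{supersingular}
Let $m=(r,l)$ be admissible with $c_r\neq0$. On this region, $U_m$ is represented up to a constant by
\[
u=1+\xi^{rp}\eta^lA_1+pA_2,\qquad A_1\in A^\times,\ A_2\in A.
\]
\end{prop}

\begin{proof}
We first treat $h,\xi,\eta$ as independent variables. For $0\leq a,b<p$, let $z_{a,b}$ be the formal sum of $[a](\xi)$ and $[b](\xi\eta)$. It is a unit times $\xi$ if $a\neq0$, and a unit times $\xi\eta$ if $a=0\neq b$. Also, $\psi_d$ is a unit times $z^{1-d^2}$. Hence $\prod\psi_d(z_{a,b})^{a^ib^j}$ is a $p$-th power times a unit $u_0\in\Z_p[[h,\xi,\eta]]$. We compute
\[
\Xi:=\dlog u_0=\sum_{(a,b)\neq0}a^ib^j\dlog\psi_d(z_{a,b})\pmod p
\]
in the basis $dh/h$, $d\xi/\xi$, $d\eta/\eta$.

For $c<p-1$, the coefficient of $\eta^c$ in $\dlog\psi_d(z_{a,b})$ is a polynomial in $b$ of degree at most $c$. Summing against $b^j$ shows that $\Xi$ is divisible by $\eta^l$.

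On $\bar E$, write $\dlog\psi_d=\sum_{N\geq0}\gamma_Nz^{N-1}dz$. This form is fixed by the Cartier operator, so $\gamma_{rp}=\gamma_r$. The second logarithmic derivative of $\psi_d$ is $d^2(\wp-\wp\circ[d])$, so
\[
(r-1)\gamma_r=(d^2-d^r)c_r\neq0.
\]
Modulo $(h,\xi^{p^2-1})$ we may replace $z_{a,b}$ by $a\xi+b\xi\eta$ in $\Xi$. This gives $\Xi\equiv\sum_N\gamma_N\Xi_N$, where
\[
\Xi_N:=\sum_{(a,b)\neq0}a^ib^j(a\xi+b\xi\eta)^{N-1}\,d(a\xi+b\xi\eta).
\]

By homogeneity in $(a,b)$, we have $\Xi_N=0$ unless $N=r+c(p-1)$ with $c\geq0$. If $c<r$, the base $p$ digits of $N-1$ sum to $r-1$. The summand is then a polynomial function on $\F_p^2$ of degree $p-1<2(p-1)$, and again $\Xi_N=0$. If $c=r$, then $N=rp$. Using $\binom{rp-1}{k}\equiv(-1)^k$ for $k<p$, we get
\[
\Xi_{rp}\equiv(-1)^{l-1}\xi^{rp}\eta^l\,\frac{d\eta}{\eta}\pmod{\xi^{rp}\eta^{l+1}}.
\]

Let $\fa$ be the monomial ideal $\eta^l\cdot(h,\xi^{rp+1},\xi^{rp}\eta)$. We have shown that, for a suitable $\varepsilon\in\Z_p^\times$, the differential of $u_1:=u_0/(1+\varepsilon\xi^{rp}\eta^l)$ has coefficients in $\fa$ modulo $p$. So every monomial of $u_1\bmod p$ outside $\fa$ is a $p$-th power. Hence $u_1$ is a $p$-th power times an element of $1+\fa+(p)$. By \eqref{annulus}, the ideal $\fa$ maps into $\xi^{rp}\eta^l\cdot(\xi,\eta)A$, and the proposition follows.
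\end{proof}

As in the ordinary case, only the first part of the next lemma is needed for regular primes.

\begin{lemma}\label{ssnonzero}
Fix a parity.
\begin{enumerate}
\item There is $r\in[4,12]$ with $c_r\neq0$ and $r/e$ of that parity.
\item There is an effective absolute constant $C_1$ such that, if $M\geq12$ and $C_1M<p-1$, then there is such an $r$ in $(M,C_1M]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $c_4=g_2/20$ and $c_6=g_3/28$. Set $Y:=z^2\wp$ and $\mathcal L:=(z\frac d{dz}-2)(z\frac d{dz}-3)$. The Weierstrass equation gives
\begin{equation}\label{ode}
\mathcal LY\equiv6Y^2-\tfrac12g_2z^4\pmod{z^p}.
\end{equation}
If $e=2$, then $c_4c_6\neq0$. If $e>2$, then $c_e\neq0$, and the coefficient of $z^{2e}$ in \eqref{ode} shows that $c_{2e}\neq0$. This proves (1).

For (2), write $Y\equiv Y_0+Y_1\pmod{z^{p-1}}$ according to the parity of $r/e$. The order of $Y_1$ is at most $6$. Suppose that one of $Y_0,Y_1$ has no terms of degree in $(M,C_1M]$, so that it agrees to order $C_1M$ with a polynomial of degree at most $M$. The odd part of \eqref{ode} expresses $Y_0$ rationally in terms of $Y_1$ and $\mathcal LY_1$. The even part expresses $Y_1^2$ in terms of $Y_0$ and $\mathcal LY_0$.

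In either case, $\wp$ agrees to order $C_1M-O(1)$ with an algebraic function $f$ that has degree at most $2$ over $\F_p(z)$ and $O(M)$ poles, on a curve of genus $O(M)$. The function $(df/dz)^2-4f^3+g_2f+g_3$ then has $O(M)$ poles and a zero of order $C_1M-O(1)$. For $C_1$ large it vanishes identically. So $(f,df/dz)$ is a morphism from a complete curve to $\bar E$ that pulls $dx/y$ back to $dz$. This is impossible, since $dz$ has a pole above $z=\infty$.
\end{proof}

\section{Points in the tower}\label{proofs}

From now on $p>C^\iota$, where $C$ is large enough for the inequalities used below when $\iota\geq1$. We call an integer $s$ \textbf{suitable for $r$} if $s$ is odd and both $s$ and $r-s$ are regular. When $\iota=0$ this just means that $s$ is odd.

\subsection{The higher layers}

\begin{proof}[Proof of Theorem \ref{descent}]
Suppose that $x\in X(K)$ and $\sigma x\neq x$. Then $x$ is not a cusp. The group $\SL_2(\F_p)$ acts on $X$ over $K_1$, so we may change the basis $(P,Q)$ freely. In each case we find $m$, $w$ and $\Upsilon$ as in Proposition \ref{key} such that
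\begin{equation}\label{goal}
v(\Upsilon-1)\leq v(w)+l\quad\text{and}\quad\ord(\Upsilon-1)\text{ is suitable for }r.
\end{equation}
Since $l\leq p-4$, this contradicts that proposition.

\smallskip
\emph{Cuspidal or ordinary reduction.}
We may assume that the reduction $\bar x$ lies on $\mathrm{Ig}$, and that it equals $\infty$ if it is a cusp. The completed local ring at $\bar x$ is $\Z_p[\zeta][[S]]$. Set $S_0:=S(x)$, $w:=\sigma S_0-S_0\neq0$ and $k:=\ord w$.

Let $u$ be as in Proposition \ref{ordinary} and set $\Upsilon:=u(\sigma S_0)/u(S_0)$. If $df_{l-1,i}$ does not vanish at $\bar x$, then $v(\Upsilon-1)=v(w)+l$. In that case $s:=\ord(\Upsilon-1)$ satisfies
\[
s\equiv l+k,\qquad r-s\equiv-i-k\pmod{p-1}.
\]

At $\infty$ the differential never vanishes, because $f_{l-1,i}=t+O(t^2)$. We take $r=4$, and let $l$ run over the first $2\iota+1$ integers $\geq4$ with $l+k$ odd. One of them makes $s$ suitable.

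At an ordinary point we need $f_{l,i+1}(\bar x)\neq0$. If $\iota=0$, Lemma \ref{ordnonzero}(1) provides such a pair for either parity of $l$. If $\iota\geq1$, we apply Lemma \ref{ordnonzero}(2) with $(\alpha,\beta)=(l,i+1)$. Here $\mathcal A$ and $\mathcal B$ consist of the classes for which $l+k$, respectively $-i-k$, is odd but not regular. This gives \eqref{goal}.

\smallskip
\emph{Supersingular reduction.}
The elliptic curve $E$ at $x$ acquires good reduction $\bar E/\F_p$ over $L'$. The valuation filtration on its formal group over $\CO_{L'}$ has graded pieces of order $p$. So we may choose the basis with $|z(Q)|<|z(P)|$. We use the notation of \S\ref{sssection}, and write $\xi,\eta\in\fm$ for the values at $x$.

By Hensel's lemma, \eqref{annulus} determines $\eta$ from $\xi$. Hence $w:=\sigma\xi/\xi-1$ is non-zero. The same equation gives $\sigma\eta/\eta\equiv1-w\pmod{w\fm}$.

Let $m$ be admissible with $c_r\neq0$. Let $u$ be as in Proposition \ref{supersingular} and set $\Upsilon:=\sigma(u(x))/u(x)$. Then
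\[
\Upsilon-1\in\xi^{rp}\eta^lw\,\CO_{L'}^\times+pw\,\CO_{L'}.
\]
Since $(p+1)v(\xi)+v(\eta)=1$ and $r\leq l$, we have $v(\xi^{rp}\eta^l)<l<v(p)$. Thus
\begin{equation}\label{ssval}
v(\Upsilon-1)=v(\xi^{rp}\eta^lw)<v(w)+l.
\end{equation}
This valuation exceeds $1$, by Lemma \ref{localfield}(2) and the bound $rp\,v(\xi)>p^{1-n}$.

If $v(w)<2$, we are in case (1) of Proposition \ref{key}. If $v(w)\geq2$, then Lemma \ref{localfield}(2) gives $\xi=\xi_0(1+S_0)$ with $\xi_0\in F'$ and $S_0\in\fm$. Substituting $\xi_0(1+S)$ for $\xi$ in \eqref{annulus} and solving for $\eta\in\CO_{F'}[[S]]$ puts us in case (2).

It remains to choose $m$. The Weber function of $E$ at $P$ lies in $L$, and it equals $\xi^{-e}$ times the value of a unit power series. Taking its valuation, and then comparing it with its image under $\sigma$, shows that $\delta:=e\ord\xi$ and $k:=\ord w$ are integers. So is
\[
\rho:=\ord\eta=p^{n-1}-\frac{p+1}{e}\,\delta.
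\]
By \eqref{ssval}, $s:=\ord(\Upsilon-1)$ is an integer, and
\[
s\equiv\frac re\,\delta+l\rho+k\pmod{p-1}.
\]
Let $g:=\gcd(\rho,p-1)$. The formula for $\rho$ shows that $\delta$ is prime to $g$ and that $e\equiv2\delta\pmod g$. Therefore
\begin{equation}\label{modg}
s\equiv\frac re\,\delta+k,\qquad r-s\equiv\frac re\,\delta-k\pmod g.
\end{equation}

At least one of $\rho$ and $\delta$ is odd. By Lemma \ref{ssnonzero}(1), there are $r_0\in[4,12]$ with $c_{r_0}\neq0$ and $l_0\in\{r_0,r_0+1\}$ for which $s$ is odd. The pair $(r_0,l_0)$ is admissible, as $13\leq p-4$. This proves \eqref{goal} when $\iota=0$.

Now let $\iota\geq1$. If $(p-1)/g>4\iota$, we keep $r=r_0$ and take $l=l_0,l_0+2,\dots,l_0+4\iota$. These give $2\iota+1$ distinct odd classes $s$, one of which is suitable.

Otherwise $g\geq(p-1)/4\iota>12C_1^{2\iota}$. Lemma \ref{ssnonzero}(2) gives $2\iota+1$ values $r\leq12C_1^{2\iota}$ with $c_r\neq0$ and $r/e\equiv r_0/e\pmod2$. For each of them we take $l:=r+l_0-r_0$, so that $s$ is odd. By \eqref{modg}, the resulting classes $s$ are pairwise distinct, and so are the classes $r-s$. Hence one of these choices satisfies \eqref{goal}.
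\end{proof}

\subsection{The first layer}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{descent}, it suffices to exclude a non-cuspidal point $x\in X(K_1)$. Let $E$ be the corresponding elliptic curve.

If the reduction is supersingular, then \eqref{annulus} gives $(p+1)v(\xi)<1$. This is impossible, since $v(\xi)\geq1/12$.

Suppose that the reduction $\bar x\in\mathrm{Ig}$ is ordinary. By Lemma \ref{ordnonzero}, applied with $(\alpha,\beta)=(l-1,i)$, there is an admissible $m$ with $l$ odd and regular and $f_{l-1,i}(\bar x)\neq0$. By Proposition \ref{ordinary}, the class $\kappa_m([x]-[\infty])^{(l)}$ is represented in $L$ by a unit $b$ with $v(b-1)=l$. As $1<l<p$, such a unit does not lie in $\mu_pL^{\times p}$. This contradicts \eqref{oddpart}.

Finally, suppose that $x$ reduces to $\infty$. Then $E$ is the Tate curve with parameter $t^p$ for some $t\in L$ with $0<|t|<1$. For $c\in\F_p$, the quotient of $E$ by $\langle t\zeta^c\rangle$, together with the image of $E[p]$, is a point $x_c\in X_0(p)(K_1)$. Its parameter at the cusp $\infty$ of $X_0(p)$ is $t\zeta^c$.

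By Mazur \cite{mazureis}, $J_0(p)$ has a non-zero quotient with finitely many rational points. Let $\sum a_Nq^N$ be a normalized newform belonging to this quotient, with its coefficients embedded in $\bar\Z_p$. The trace to $\Q$ of $[x_c]-[\infty]$ has torsion image in the quotient, so its logarithm there vanishes. Let $\sigma_b$ be the automorphism with $\sigma_b\zeta=\zeta^b$. We obtain
\[
\sum_{N\geq1}\frac{a_N}{N}\sum_{b\in\F_p^\times}\sigma_b(t)^N\zeta^{bcN}=0\qquad\text{for all }c\in\F_p.
\]
Multiplying by $\zeta^{-c}$ and summing over $c$ gives
\[
\sum_{p\nmid N}\frac{a_N}{N}\,\sigma_N^{-1}(t)^N=0.
\]
The term $N=1$ has strictly smaller valuation than all the others, which is a contradiction.
\end{proof}

\subsection{The remaining primes}

The primes $7$, $11$ and $13$ are left out because our choices of admissible pairs require $l\leq13$ and $l\leq p-4$ to be compatible.

For highly irregular primes, Propositions \ref{key}, \ref{ordinary} and \ref{supersingular} remain valid. What is missing is a pair $(r,l)$ for which the leading term is non-zero and both relevant eigenspaces of the class group vanish. The bound $\iota\leq p/4+O(1)$ that follows from the class number formula is too weak for our counting. Any bound $\iota=o(\log p)$ would extend Theorem \ref{main} to all sufficiently large primes.

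\end{document}
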